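\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\textup{i}}
\newcommand{\Tr}{\textup{Tr}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\bm}{\mathbf m}
\newcommand{\mcl}{\mathcal L}
\newcommand{\mcm}{\mathcal M}
\newcommand{\mca}{\mathcal A}
\newcommand{\mcg}{\mathcal G}
\newcommand{\mcv}{\mathcal V}

\title{Diffusive limit for the Hamiltonian dynamics of a quantum particle coupled to the density fluctuations of a gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
I consider a nonrelativistic quantum particle in $\R^3$ coupled to the density fluctuation field of an ideal gas at positive temperature. This is a translation-invariant Hamiltonian system whose golden-rule rates are those of the quantum linear Boltzmann equation in the Born approximation. For arbitrary masses and any sufficiently small \emph{fixed} coupling, I prove that the position obeys a central limit theorem as time tends to infinity, that its variance grows linearly, and that the outcomes of successive position measurements converge to those of a Brownian motion. The diffusion constant agrees to leading order with the Boltzmann prediction. No Markov approximation, lattice, or momentum cutoff is used.
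\end{abstract}

\section{Introduction}

A particle immersed in a gas at thermal equilibrium should perform a Brownian motion on large scales. The traditional explanation has two steps. One first passes from mechanics to a linear Boltzmann equation, in a limit where the interaction becomes weak or rare and the number of collisions stays bounded. One then proves a central limit theorem for that equation by letting the number of collisions grow. These steps do not combine to a statement about the long-time behavior of any one mechanical system, because the memory effects discarded in the first could accumulate during the second.

For a quantum particle, the intermediate description is the quantum linear Boltzmann equation developed in~\cite{Diosi,Vacchini,Hornberger} and reviewed in~\cite{VaccHorn}. Clark~\cite{Clark} carried out the second step for this equation with hard-sphere scattering. He proved that the rescaled position distribution converges to a Gaussian, together with its second moments.

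Here I prove such a theorem directly for a unitary dynamics, with all parameters held fixed as $t\to\infty$. The particle moves in $\R^3$ with kinetic energy $P^2/2M$, and it is coupled through a pair potential to the Gaussian field of density fluctuations of an ideal Maxwell--Boltzmann gas. This field is the high-density limit of the gas. It retains the recoil of the gas particles, and their slow motion gives it correlations that decay only as $t^{-3}$. For the gas of particles at large finite density, I obtain diffusion over a number of collisions that grows as a power of the density. I do not reach infinite times at finite density, and hard spheres are not covered.

The earlier mathematical results are of two kinds. In the first, the time is limited in terms of the coupling $\lambda$. Erd\H{o}s~\cite{Erdos} derived a Boltzmann equation for a particle coupled to phonons at times of order $\lambda^{-2}$. Erd\H{o}s, Salmhofer, and Yau~\cite{ESY} proved diffusion in a random potential at times $\lambda^{-2-\kappa}$ for a small $\kappa>0$; see also~\cite{BDH}. In the second kind, $\lambda$ is fixed and $t\to\infty$. De Roeck, Fr\"ohlich, and Pizzo~\cite{DFP} treated a lattice particle with an independent reservoir at each site. De Roeck and Fr\"ohlich~\cite{DF} treated a single Bose field in dimension $d\geq4$, and De Roeck and Kupiainen~\cite{DK} reached $d\geq3$ by a renormalization group analysis. The last article is the closest to this one. In~\cite{DF,DK} the particle lives on a lattice, carries a spin that supplies the mixing, and has a mass of order $\lambda^{-2}$. Removing the large mass is posed as a problem in~\cite{DK}. None of these three restrictions is present below, although my reservoir is different and my theorem does not contain theirs. I am not aware of a published result of the second kind for a Schr\"odinger particle in the continuum, where the velocity is unbounded.

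Section~\ref{SecModel} contains the model and the statements. Section~\ref{SecDyson} constructs the dynamics, and Sect.~\ref{SecMemory} derives an exact master equation with an integrable memory kernel. Sections~\ref{SecMom}--\ref{SecConst} analyze this kernel at high momentum and at small wave number. The main theorem is proved in Sect.~\ref{SecProof}, and the gas at finite density is treated in the appendix.

\section{Model, results, and discussion}\label{SecModel}

\subsection{The model and the main theorem}

I set $\hbar=1$ and $\br{x}=(1+|x|^2)^{1/2}$. Let $M$ be the mass of the test particle, $m$ the mass of a gas particle, and $m_*=\frac{mM}{m+M}$. Let $r(p')=(\frac{\beta}{2\pi m})^{3/2}e^{-\beta|p'|^2/2m}$ be the momentum distribution of the gas. The pair potential $V$ is real, radial, and nonzero. I assume that for some $b>0$ its Fourier transform $\widehat V(q)=\int e^{-\ii q\cdot x}V(x)dx$ is analytic in $\{q\in\mathbb C^3:|\textup{Im}\,q|<b\}$ and satisfies there
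\begin{equation}\label{AssV}
|\widehat V(q)|\leq Ce^{-b|\textup{Re}\,q|}.
\end{equation}
A Gaussian is an example. Put
$$\kappa(q)=(2\pi)^{-3}\widehat V(q)^2,\qquad W(p)=e^{b\br{p}/4},\qquad \alpha=(2m\beta)^{-1},\qquad v=p/M.$$

Let $\mathcal F$ be the bosonic Fock space over $L^2(\R^6,dp'dq)$, with vacuum $\Omega$. A quantum $(p',q)$ represents a gas particle that has been moved from momentum $p'$ to momentum $p'+q$. Its energy is $\omega(p',q)=(|p'+q|^2-|p'|^2)/2m$. The Hamiltonian on $L^2(\R^3)\otimes\mathcal F$ is
\begin{equation}\label{Ham}
H=\frac{P^2}{2M}+d\Gamma(\omega)+\lambda\phi(X),\qquad \phi(x)=\mathsf a^*(\mathsf f_x)+\mathsf a(\mathsf f_x),\qquad \mathsf f_x(p',q)=e^{-\ii q\cdot x}\sqrt{\kappa(q)r(p')}.
\end{equation}
The freely evolving field has the covariance
\begin{equation}\label{Cov}
\langle\Omega|\phi(x,u)\phi(0,0)\Omega\rangle=\int_{\R^3}dq\,\kappa(q)e^{\ii q\cdot x}\zeta(q,u),\qquad \zeta(q,u)=e^{-\alpha u^2|q|^2-\ii u|q|^2/2m}.
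\end{equation}
This is exactly the covariance of $\eta^{-1/2}\sum_jV(x-x_j(u))$ in the free quantum Maxwell--Boltzmann gas of density $\eta$. For $\rho$ in the trace class $\mathcal B_1(L^2(\R^3))$, the reduced state of the particle is
$$\rho_t=\Phi_t\rho=\Tr_{\mathcal F}\big[e^{-\ii tH}(\rho\otimes|\Omega\rangle\langle\Omega|)e^{\ii tH}\big].$$
I write $X(t)=e^{\ii tH}Xe^{-\ii tH}$. The Boltzmann diffusion constant $D_{\textup{kin}}>0$ is defined in~(\ref{Dkin}) and does not depend on $\lambda$.

\begin{theorem}\label{MainThm}
Fix any $m,M,\beta>0$ and $V$ as above. There are $\lambda_0,C>0$ such that for every $0<\lambda\leq\lambda_0$ there is a $D>0$, with $|D-\lambda^{-2}D_{\textup{kin}}|\leq C$, for which the following statements hold for every density matrix $\rho$.
\begin{enumerate}
\item As $t\to\infty$, the distribution of $t^{-1/2}X$ in the state $\rho_t$ converges to the centered Gaussian with covariance $2DI_3$. Moreover, if $\lambda^2t\geq1$, $\xi\in\R^3$, and $k=\lambda t^{-1/2}\xi$, then
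\begin{equation}\label{Rate}
\big|\Tr[e^{\ii k\cdot X}\rho_t]-e^{-\lambda^2D|\xi|^2}\Tr[e^{\ii k\cdot X}\rho]\big|\leq C\,\Tr[W(P)\rho]\,\br{\xi}^3(\lambda^2t)^{-1/3}.
\end{equation}
\item If $\Tr[|X|^2\rho]$ and $\Tr[W(P)\rho]$ are finite, then
$$t^{-1}\Tr[X_iX_j\rho_t]=2D\delta_{i,j}+O(t^{-1/3})\quad\text{as}\quad t\to\infty.$$
\item Let $0<t_1<\dots<t_n$, let $F_1,\dots,F_n:\R^3\to\mathbb C$ be bounded Borel functions that are continuous almost everywhere, and put
$$Y_N=F_n\big(N^{-1/2}X(Nt_n)\big)\cdots F_1\big(N^{-1/2}X(Nt_1)\big).$$
If $\mathbf B_t$ is a Brownian motion starting at $0$ with covariance $2DtI_3$, then
$$\lim_{N\to\infty}\Tr\big[Y_N(\rho\otimes|\Omega\rangle\langle\Omega|)Y_N^*\big]=\mathbb E\Big[\prod_{j=1}^n|F_j(\mathbf B_{t_j})|^2\Big].$$
\end{enumerate}
\end{theorem}

When the $F_j$ are indicator functions, the trace in Part (3) is the probability of a given sequence of outcomes for $n$ successive projective measurements of the position.

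\subsection{Discussion}

\subsubsection{The gas at finite density}

The field $\phi$ is related to the particle model behind~\cite{VaccHorn} as follows. Take a Poisson number of distinguishable gas particles, with mean $\eta(2\pi)^{3/2}L^3$. Let them be independent, each in the Gaussian state whose Wigner function is proportional to $e^{-|x|^2/2L^2}r(p')$. This state exists for large $L$, and the density of the gas at the origin is $\eta$. Let $\Phi_t^{\eta,L}$ be the reduced dynamics of the test particle for the Hamiltonian
$$\frac{P^2}{2M}+\sum_j\frac{p_j^2}{2m}+\frac{\lambda}{\sqrt\eta}\sum_jV(X-x_j).$$

\begin{theorem}\label{GasThm}
The strong limit $\Phi_t^\eta=\lim_{L\to\infty}\Phi_t^{\eta,L}$ exists on $\mathcal B_1(L^2(\R^3))$. For $\lambda\leq1$ and $\lambda t\leq\sqrt\eta$, it satisfies $\|\Phi_t^\eta-\Phi_t\|\leq C\lambda^3\eta^{-1/2}t$. Consequently, the distribution of $(2Dt)^{-1/2}X$ in the state $\Phi^\eta_t\rho$ converges to a standard Gaussian along any sequence of parameters with $\lambda\leq\lambda_0$, $\lambda^2t\to\infty$, and $\lambda t/\sqrt\eta\to0$.
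\end{theorem}

The replacement of a dense gas by a linearly coupled field is a familiar idea; see~\cite{LP} for a Bose condensate. A classical tagged particle in a dense free gas is studied, with a different scaling, in~\cite{BLB}.

\subsubsection{The diffusion constant}

Fermi's golden rule gives the rate $\lambda^2\mathcal J(p,q)$ for a jump from $p$ to $p+q$, where
\begin{equation}\label{Rates}
\mathcal J(p,q)=\kappa(q)\int_\R du\,e^{-\alpha u^2|q|^2-\ii u(q\cdot v+|q|^2/2m_*)}=\kappa(q)\frac{\sqrt{2\pi m\beta}}{|q|}\,e^{-\frac{m\beta}{2}\left(\frac{q\cdot v}{|q|}+\frac{|q|}{2m_*}\right)^2}.
\end{equation}
The rates $\lambda^2\mathcal J$ are those of~\cite{VaccHorn,Clark} for the Born amplitude $-\frac{m_*}{2\pi}\lambda\eta^{-1/2}\widehat V(q)$. Let $\mathfrak p_t$ be the jump process with generator
$$\mcl^*\chi(p)=\int_{\R^3}dq\,\mathcal J(p,q)\big(\chi(p+q)-\chi(p)\big).$$
It is reversible with respect to the Maxwell distribution $\nu(dp)\propto e^{-\beta|p|^2/2M}dp$, and I define
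\begin{equation}\label{Dkin}
D_{\textup{kin}}=\frac1{3M^2}\int_0^\infty dt\,\mathbb E_\nu[\mathfrak p_t\cdot\mathfrak p_0].
\end{equation}
Thus $\lambda^{-2}D_{\textup{kin}}$ is the Green--Kubo term of~\cite{Clark} for the Born amplitude. (My $D$ is half the limiting variance per coordinate and unit time.) The other term in~\cite{Clark}, which describes spatial jumps, would be of order $\lambda^2$ here and is not resolved by my estimate of $D$. An exact formula for $D$ is given in~(\ref{DefD}). Since~(\ref{Rate}) is uniform in $\lambda$, the weak-coupling and diffusive limits can also be taken simultaneously, at any relative speed.

\subsubsection{Remarks on the proof}

There are two obstacles. The first is that the Dyson series only gives bounds of the form $e^{C\lambda^2t}$. I rearrange it into a master equation whose memory kernel is $O(\lambda^2\br{t}^{-3})$ for all $t$. The property of the gas that permits this is $\int\kappa(q)|\zeta(q,u)|dq=O(u^{-3})$, with the absolute value inside the integral. It fails for the fields of~\cite{DF,DK}. The rearrangement adapts three tools of statistical mechanics: the Kirkwood--Salsburg equations~\cite{Ruelle}, interpolation by decoupling parameters~\cite{Brydges}, and the lace expansion~\cite{BS}. A different polymer expansion was used for confined quantum systems in~\cite{DKpolymer}.

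The second obstacle is specific to the continuum. The proof in~\cite{Clark} rests on a spectral gap, which hard spheres provide. For a smooth potential, a particle of large momentum $p$ collides at a rate of order $\lambda^2|p|^{-1}$ and loses momentum at a rate of order $\lambda^2|p|^{-2}$. There is no gap, and a memory correction of size $\lambda^4$ could in principle overwhelm the friction. I show that the correction is in fact $O(\lambda^4\br{p}^{-2})$. Its long-time part is estimated together with an exponential moment of the momentum, by a continuity argument. I then replace analytic perturbation theory by the perturbed test function method~\cite{PSV}.

From now on $g=\lambda^2\leq1$ is taken sufficiently small. Unless I say otherwise, the constants $C,c>0$ depend only on $m,M,\beta,V,b$.

\section{Existence of the dynamics and the Dyson series}\label{SecDyson}

The number operator $\mathcal N$ commutes with the uncoupled Hamiltonian, while $\phi(X)$ changes it by one and is bounded relative to $(\mathcal N+1)^{1/2}$. On a unit vector with at most $n_0$ quanta, the $n$th term of the Dyson series therefore has norm at most $(C|t|)^n\sqrt{(n+n_0)!}/n!$. The series converges for all $t$ and defines in the usual way the unitary group $e^{-\ii tH}$.

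On $\mathcal B_1(L^2(\R^3))$, let
$$U_t\rho=e^{-\ii tP^2/2M}\rho\, e^{\ii tP^2/2M},\qquad E_q^+\rho=e^{\ii q\cdot X}\rho,\qquad E_q^-\rho=\rho\, e^{-\ii q\cdot X}.$$
A \emph{line} is a tuple $\ell=(s,s',q,\sigma,\epsilon)$ with $s<s'$, $q\in\R^3$, $\sigma=\pm$, and $\epsilon\in\{0,1\}$. It inserts the operator $E_q^\sigma$ at time $s$. At time $s'$ it inserts $E_q^{-\sigma}$ if $\epsilon=1$ (a \emph{gain} line), and $E_{-q}^{\sigma}$ if $\epsilon=0$ (a \emph{loss} line). I call these two insertions its vertices. The line \emph{crosses} $\tau$ if $s<\tau<s'$. Lines are integrated against the complex measure
$$d\mu(\ell)=(2\epsilon-1)\,\kappa(q)\,\zeta\big(q,\sigma(s'-s)\big)\,ds\,ds'\,dq,$$
which includes the sum over $\sigma$ and $\epsilon$. A \emph{diagram} is a finite set of lines. Its vertex times are distinct outside a null set.

A \emph{mark} is a triple $(\tau,O,\theta)$, where $O$ is an operator to be inserted at time $\tau$ and $\theta\in[0,1]$. For a list $\bm$ of marks at times $0\leq\tau_1\leq\dots\leq\tau_n\leq t$, let $U_t[\bm,\ell_1,\dots,\ell_N]$ be the free evolution over $[0,t]$ with all the insertions made in chronological order. Define
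\begin{equation}\label{Dyson}
\Phi_t[\bm]=\sum_{N=0}^\infty\frac{g^N}{N!}\int_{\ell_j\subset[0,t]}\prod_{j=1}^N\Big(d\mu(\ell_j)\prod_{i:\,\ell_j\text{ crosses }\tau_i}\theta_i\Big)\,U_t[\bm,\ell_1,\dots,\ell_N].
\end{equation}
By Wick's theorem and~(\ref{Cov}), $\Phi_t=\Phi_t[\emptyset]$. More generally, suppose that all $\theta_i=1$ and that the $O_i$ multiply from the left and right by bounded operators. Then $\Phi_t[\bm]$ is obtained by applying the $O_i$ during the coupled unitary evolution and tracing out the field at the end.

I call a function $w:\R^3\to[1,\infty)$ a \emph{weight} if $w(p+q)\leq e^{b|q|/4}w(p)$ for all $p,q$. Examples are $(W+y)^\gamma$ with $y\geq0$ and $0\leq\gamma\leq1$. Let $\|\rho\|_w$ be the trace norm of $w(P)^{1/2}\rho\, w(P)^{1/2}$. The corresponding operator norms are denoted by $\|\cdot\|_{w\to w'}$, or by $\|\cdot\|_w$ if $w'=w$. For every weight, $U_t$ is an isometry and $\|E_q^\pm\|_w\leq e^{b|q|/8}$. The lines of length $u$ thus contribute at most
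\begin{equation}\label{Defh}
h(u)=4\int_{\R^3}dq\,\kappa(q)e^{b|q|/4-\alpha u^2|q|^2}\leq C\br{u}^{-3}.
\end{equation}
Put $\bar h=\int_0^\infty\br{u}h(u)du<\infty$. Given weights $w_0,\dots,w_n$, I write $\|\bm\|=\prod_i\|O_i\|_{w_{i-1}\to w_i}$. Termwise estimation of~(\ref{Dyson}) gives, for all weights,
\begin{equation}\label{Crude}
\|\Phi_t[\bm]\|_{w_0\to w_n}\leq e^{g\bar ht}\|\bm\|,\qquad \|\Phi_{t+\delta}-U_\delta\Phi_t\|_w\leq e^{g\bar ht}(e^{g\bar h\delta}-1).
\end{equation}
This absolute convergence justifies the rearrangements and termwise differentiations below.

\section{The memory kernel and the fiber decomposition}\label{SecMemory}

\subsection{The memory kernel}

A weight $w$ is \emph{$t$-stable} if $\|\Phi_s\|_w\leq3$ for all $s\leq t$. The constant weight $1$ is $t$-stable for every $t$. The next lemma turns stability into a bound for any number of marks.

\begin{lemma}\label{Decouple}
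Let $144\,\bar hg\leq1$. If $w_0,\dots,w_n$ are $t$-stable, then $\|\Phi_t[\bm]\|_{w_0\to w_n}\leq6^{n+1}\|\bm\|$.
\end{lemma}

\begin{proof}
Let $S$ be the least constant such that $\|\Phi_{t'}[\bm]\|_{w_0\to w_n}\leq S\,6^{n+1}\|\bm\|$ for all $t'\leq t$, all $n$, all lists of $n$ marks, and all $t$-stable weights. It is finite by~(\ref{Crude}). For $n=0$ the inequality holds with the constant $\frac12$. For $n\geq1$, regard $\Phi_{t'}[\bm]$ as a function $F(\theta_1)$ and write
$$F(\theta_1)=F(0)+\int_0^{\theta_1}F'(\theta)d\theta.$$
In $F(0)$ no line crosses $\tau_1$. Hence $F(0)=\Phi_{t'-\tau_1}[\bm']\,O_1\Phi_{\tau_1}$, where $\bm'$ consists of the other $n-1$ marks, shifted in time. Its norm is at most $3S\,6^n\|\bm\|$.

The derivative selects one line crossing $\tau_1$. I regard its two vertices as new marks with $\theta=1$, across which the weight does not change. The other lines then sum to an expression~(\ref{Dyson}) with $n+2$ marks. Since $\int_{s<\tau_1<s'}h(s'-s)\,ds\,ds'\leq\bar h$, the norm of $F'$ is at most $g\bar hS\,6^{n+3}\|\bm\|$. Altogether,
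$$S\leq\max\{\tfrac12,\,(\tfrac12+36g\bar h)S\}\leq\max\{\tfrac12,\tfrac34S\},$$
and therefore $S\leq\frac12$.
\end{proof}

A diagram is \emph{connected} if the union of its intervals $[s_j,s_j']$ is an interval. The memory kernel is $K(t)=\sum_{n\geq1}g^nK^{(n)}(t)$, where
$$K^{(n)}(t)=\frac1{n!}\int_{\textup{connected}}\prod_{j=1}^nd\mu(\ell_j)\,\delta(\min_js_j)\,\delta(\max_js_j'-t)\,U_t[\ell_1,\dots,\ell_n].$$
I define $K(t)[\bm]$ in the same way when there are marks in $(0,t)$ with $\theta_i=1$. Splitting off the last connected component of each diagram gives the exact equation
\begin{equation}\label{Volterra}
\Phi_t=U_t+\int_{0<s<s'<t}ds\,ds'\,U_{t-s'}K(s'-s)\Phi_s.
\end{equation}
Since $\Tr[e^{\ii k\cdot X}(E_q^{-\sigma}-E_{-q}^\sigma)\rho]=0$, the sum over $\epsilon$ for the line ending at $t$ gives the local conservation of probability
\begin{equation}\label{Ward}
\Tr\big[e^{\ii k\cdot X}K(t)[\bm]\rho\big]=0\qquad\text{for all }k\in\R^3.
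\end{equation}

\begin{proposition}\label{Kernel}
If $\bm$ has $n\geq0$ marks and $w_0,\dots,w_n$ are $t$-stable, then
$$\|K(t)[\bm]\|_{w_0\to w_n}\leq C6^ng\br{t}^{-3}\|\bm\|.$$
Neither $C$ nor the required smallness of $g$ depends on $t$, $\bm$, or the weights.
\end{proposition}

\begin{proof}
Consider a diagram whose first line $\ell_1$ starts at $0$. I select further lines from it recursively. Suppose that $\ell_1,\dots,\ell_N$ have been selected, with $s_1'<\dots<s_N'$. Give a factor $\theta_N$ to every line crossing $s_N'$, and apply $1=F(1)=F(0)+\int_0^1F'$ to the product $F(\theta_N)$ of these factors. The term $F(0)$ is the indicator that no line crosses $s_N'$, and for this term I stop. The derivative selects a line $\ell_{N+1}$ with $0<s_{N+1}<s_N'<s_{N+1}'$, and for this term I continue.

This procedure writes the number $1$ as a finite sum of integrals of nonnegative terms. In a term that stops at step $N$, the component of $\ell_1$ spans exactly $[0,s_N']$. The diagram is then connected if and only if all its lines lie in that interval. Insert this decomposition in the definition of $K(t)[\bm]$ and sum over the unselected lines. The result is
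$$K(t)[\bm]=\sum_{N\geq1}g^N\int\prod_{j=1}^Nd\mu(\ell_j)\,\delta(s_1)\delta(s_N'-t)\prod_{j=2}^N\mathbf 1_{\{0<s_j<s_{j-1}'<s_j'\}}\int_{[0,1]^{N-1}}d\theta\;\pi_N\,\Phi_t[\bm'].$$
Here $\pi_N\in[0,1]$ is the product of the factors that the selected lines received before being selected. The list $\bm'$ consists of $\bm$ and the $2N$ selected vertices. The mark at $s_j'$ has the parameter $\theta_j$ for $j<N$, and all other parameters equal $1$.

By Lem.~\ref{Decouple}, the $N$th term has norm at most $6^{n+2N+1}g^Nh_N(t)\|\bm\|$, where $h_1=h$ and
$$h_N(t)=\int_0^tds\,h(t-s)\int_s^tdt'\,h_{N-1}(t').$$
Splitting the outer integral at $s=t/2$ shows that
$$\int_0^tds\,\br{t-s}^{-3}\int_s^tdt'\br{t'}^{-3}\leq C\br{t}^{-3}\Big(\int_0^\infty\br{s}^{-2}ds+\int_0^\infty u\br{u}^{-3}du\Big).$$
Thus $h_N(t)\leq C^N\br{t}^{-3}$, and the series is geometric for small $g$.
\end{proof}

\subsection{Fiber maps}

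As in~\cite{Clark}, put $[\rho]_k(p)=\rho(p-\frac k2,p+\frac k2)$ in the momentum representation. More precisely, with the bilinear pairing $(\chi|f)=\int\chi f\,dp$,
$$(\chi|[\rho]_k)=\Tr\big[\chi(P)e^{\ii k\cdot X/2}\rho\, e^{\ii k\cdot X/2}\big].$$
Every diagram preserves the fibers. Let $n_j^+(\tau),n_j^-(\tau)\in\{0,1\}$ be the multiples of $q_j$ that the line $\ell_j$ has added by time $\tau$ to the left and right momenta. Then $n_j^+-n_j^-=\sigma_j\mathbf 1_{(s_j,s_j')}$. The transpose of the action of $U_t[\ell_1,\dots,\ell_n]$ on the fiber $k$ sends $\chi$ to the function
\begin{equation}\label{FiberDiagram}
\exp\Big(\ii k\cdot\int_0^t\bar v(\tau)d\tau-\ii\sum_j\sigma_jq_j\cdot\int_{s_j}^{s_j'}\bar v(\tau)d\tau\Big)\,\chi\Big(p+\sum_j\epsilon_jq_j\Big),
\end{equation}
where $\bar v(\tau)=v+\frac1{2M}\sum_i(n_i^++n_i^-)(\tau)q_i$. A mark at $\tau$ with the operator $\mathsf v\rho=\frac1{2M}\{P,\rho\}$ multiplies~(\ref{FiberDiagram}) by $\bar v(\tau)$. For a map $T$ that preserves fibers, I denote its action on the fiber $k$ by $T_k$ and the transpose by $T_k^*$.

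\begin{lemma}\label{Fiber}
Let $|k|\leq1$ and let $w,w'$ be weights. Then $\int w|[\rho]_k|\leq C\|\rho\|_w$. If $|\chi|\leq w'$, then $|T_k^*\chi|\leq C\|T\|_{w\to w'}\,w$ almost everywhere.
\end{lemma}

\begin{proof}
The values $w(p\pm\frac k2)$ are comparable to $w(p)$. The first statement follows from the singular value decomposition of $w(P)^{1/2}\rho\, w(P)^{1/2}$ and the Cauchy--Schwarz inequality. Conversely, any $f$ can be factored as $f(p)=\psi_1(p-\frac k2)\overline{\psi_2}(p+\frac k2)$ with both factors of modulus $|f(p)|^{1/2}$. Then $\rho=|\psi_1\rangle\langle\psi_2|$ has $[\rho]_k=f$ and $\|\rho\|_w\leq C\int w|f|$. Hence $\int w'|T_kf|\leq C\|T\|_{w\to w'}\int w|f|$, and the second statement follows by duality.
\end{proof}

Put $\mcm_k(t)=\int_0^tK_k(u)du$. By~(\ref{Volterra}), the functions $f_t=[\Phi_t\rho]_k$ satisfy
\begin{equation}\label{Master}
f_t=f_0+\int_0^tds\,\big(\ii k\cdot v+\mcm_k(t-s)\big)f_s.
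\end{equation}
The kernels $K_k(t)$ are covariant under simultaneous orthogonal transformations of $p$ and $k$. By~(\ref{Ward}), and by reversing all the signs $\sigma_j$, they also satisfy
\begin{equation}\label{Sym}
K_k(t)^*1=0,\qquad \overline{K_k(t)^*\chi}=K_{-k}(t)^*\overline\chi.
\end{equation}

\section{The momentum dynamics}\label{SecMom}

This section concerns the fiber $k=0$. I begin with the Boltzmann generator. Constants may depend on the exponent $\gamma$, of which only finitely many values will be used.

\begin{lemma}\label{Boltz}
Let $0<\gamma\leq1$.
\begin{enumerate}
\item $\mcl^*W^\gamma\leq C\mathbf 1_{\{|p|\leq C\}}-c\br{p}^{-2}W^\gamma$.
\item If $|\psi|\leq\br{p}^{-2}W^\gamma$, there is a unique $\mcg\psi\in L^2(\nu)$ with $\mcl^*\mcg\psi=\nu(\psi)-\psi$ and $\nu(\mcg\psi)=0$. It satisfies $|\mcg\psi|\leq CW^\gamma$.
\item $D_{\textup{kin}}=\nu(v_1\mcg v_1)\in(0,\infty)$.
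\end{enumerate}
\end{lemma}

\begin{proof}
Part (1): Use the coordinates $\varrho=|q|$ and $z=q\cdot v/|q|+|q|/2m_*$, in which
$$\Delta:=|p+q|^2-|p|^2=2M\varrho z-\tfrac Mm\varrho^2.$$
With $a=b\gamma/4$ and $x=\br{p+q}-\br{p}$, formula~(\ref{Rates}) gives
$$\frac{\mcl^*W^\gamma(p)}{W^\gamma(p)}=\frac{c}{|v|}\int_0^\infty d\varrho\,\varrho\,\kappa(\varrho)\int_{|z-\varrho/2m_*|\leq|v|}dz\,e^{-m\beta z^2/2}(e^{ax}-1).$$
Since $|x|\leq\varrho$, $|x|\leq|\Delta|/\br{p}$, and $x\leq\Delta/2\br{p}$, I have
$$e^{ax}-1\leq\frac{a\Delta}{2\br{p}}+\frac{a^2e^{a\varrho}\Delta^2}{\br{p}^2}.$$
The Gaussian average of $\Delta$ over $z\in\R$ is $-\frac Mm\varrho^2$. By dominated convergence, $\br{p}^2\mcl^*W^\gamma/W^\gamma$ has a negative limit superior as $|p|\to\infty$. It is also locally bounded, which proves the claim.

Part (2): I use the following result~\cite{GM},~\cite[Thm.~17.4.2]{MT}. Let $Q$ be an irreducible Markov kernel with invariant probability $\nu$. Suppose that $QF\leq F-f+C\mathbf 1_B$, where $F\geq0$ is finite and $\nu$-integrable, $f\geq1$, and $B$ is a small set. Then, for all $|\psi|\leq f$, the equation $\chi-Q\chi=\psi-\nu(\psi)$ has a solution with $|\chi|\leq C'(1+F)$, where $C'$ does not depend on $\psi$.

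The total jump rate is bounded, so $Q=1+c\mcl^*$ is a Markov kernel for small $c$. It is irreducible with respect to Lebesgue measure because $\kappa>0$ almost everywhere. For $p,p'$ in a closed ball $B$, its two-step density is bounded below by a multiple of $\int_B\kappa(y-p)\kappa(p'-y)dy$, which is continuous and positive. Hence balls are small sets. Part (1) supplies the drift condition, with $F$ and $f$ multiples of $W^\gamma$ and $\br{p}^{-2}W^\gamma$. For uniqueness, note that the Dirichlet form of $\mcl^*$ on $L^2(\nu)$ vanishes only on constants.

Part (3): With $\chi=\mcg v_1$, the spectral theorem gives $\int_0^Te^{t\mcl^*}v_1dt=\chi-e^{T\mcl^*}\chi\to\chi$ in $L^2(\nu)$. Thus $D_{\textup{kin}}=\nu(v_1\chi)=-\nu(\chi\mcl^*\chi)$. This is positive since $\chi$ is not constant.
\end{proof}

By~(\ref{Rates}) and~(\ref{FiberDiagram}), the diagrams with one line give the Boltzmann generator:
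\begin{equation}\label{OneLine}
\int_0^\infty K_0^{(1)}(u)^*du=\mcl^*.
\end{equation}
The next lemma shows that, up to times comparable to the mean free time $\br{p}/g$, the other diagrams are small compared with the drift in Lem.~\ref{Boltz}. It assumes no smoothness of the test function. Fix a smooth nonincreasing function $\vartheta$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

\begin{lemma}\label{Fast}
There is a $c_0>0$ such that for every weight $w$, every $|\chi|\leq w$, every $p\in\R^3$, and every $0<S\leq c_0\br{p}/g$,
$$\sum_{n\geq2}g^n\Big|\int_0^\infty du\,\vartheta(u/S)\,\big(K_0^{(n)}(u)^*\chi\big)(p)\Big|\leq Cg^2\br{p}^{-2}w(p).$$
\end{lemma}

\begin{proof}
Fix $n\geq2$ and the labels $\sigma_j,\epsilon_j$. The times $\mathbf t=(s_j,s_j')_{j\leq n}$ of the connected diagrams with $\min s_j=0$ form a cone $\mathcal C$ of dimension $2n-1$. Put $u_j=s_j'-s_j$ and $|\mathbf t|=\max s_j'$. By~(\ref{FiberDiagram}), the contribution of $\mathbf t$ is, up to a sign,
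$$\mathcal I(\mathbf t)=\int_{\R^{3n}}d\mathbf q\,\prod_j\kappa(q_j)\,e^{-R-\ii\Theta}\,\chi\Big(p+\sum_j\epsilon_jq_j\Big),$$
where
$$R=\alpha\sum_ju_j^2\,q_j\cdot q_j,\qquad \Theta=\sum_j\sigma_ju_j\,q_j\cdot\Big(v+\sum_ic_{ji}q_i\Big),\qquad c_{ji}=\frac{\delta_{i,j}}{2m}+\frac1{2Mu_j}\int_{s_j}^{s_j'}(n_i^++n_i^-).$$
The numbers $c_{ji}$ lie in $[0,1/m_*]$ and do not change when $\mathbf t$ is dilated. Since $\vartheta(x)=\int_1^2|\vartheta'(\tau)|\mathbf 1_{\{x\leq\tau\}}d\tau$,
\begin{equation}\label{Dilate}
\int_{\mathcal C}d\mathbf t\,\vartheta(|\mathbf t|/S)\mathcal I(\mathbf t)=\int_{\mathcal C,\,|\mathbf t|\leq S}d\mathbf t\,\widetilde{\mathcal I}(\mathbf t),\qquad \widetilde{\mathcal I}(\mathbf t)=\int_1^2d\tau\,|\vartheta'(\tau)|\tau^{2n-1}\mathcal I(\tau\mathbf t).
\end{equation}
The exponent in $\mathcal I(\tau\mathbf t)$ is $-\tau^2R-\ii\tau\Theta$. I will gain a factor $\br{p}^{-1}$ from each of $n-1$ lines by a contour shift, and one more from the integration over $\tau$.

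\medskip
\noindent(i). \emph{The contour shift.} Let $e$ be a unit vector with $v=|v|e$. Let $j_0$ be the index of a shortest gain line, or $j_0=1$ if there is no gain line. Fix $\delta>0$ with $2\delta<b$ and $4\delta/m_*\leq b/4$. For $j\neq j_0$ put
$$d_j=\sigma_ju_j-\epsilon_j\sigma_{j_0}u_{j_0},\qquad y_j=-\frac{\delta\,\textup{sgn}(d_j)}{n\br{u_j}},\qquad\text{and let}\qquad y_{j_0}=-\sum_{j\neq j_0}\epsilon_jy_j.$$
By the choice of $j_0$,
\begin{equation}\label{Shifts}
\sum_j\epsilon_jy_j=0,\qquad \sum_j\br{u_j}|y_j|\leq2\delta,\qquad \sum_j\sigma_ju_jy_j=-\frac\delta n\sum_{j\neq j_0}\frac{|d_j|}{\br{u_j}}.
\end{equation}
I replace $q_j$ by $q_j+\ii y_je$ in $\mathcal I(\tau\mathbf t)$. The first identity in~(\ref{Shifts}) shows that the argument of $\chi$ does not move. If there is a gain line, use $\sum\epsilon_jq_j$ as an integration variable in place of $q_{j_0}$. In either case the shift is justified by Cauchy's theorem in the variables $e\cdot q_j$, $j\neq j_0$, together with~(\ref{AssV}) and the bounds that follow.

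Let $\Lambda=\delta|v|/n$. After the shift, for real $q_j$ and $1\leq\tau\leq2$,~(\ref{Shifts}) gives
$$\tau\,\textup{Im}\,\Theta\leq-\Lambda\sum_{j\neq j_0}\frac{|d_j|}{\br{u_j}}+\frac b4\sum_j(1+u_j)|q_j|,$$
$$\textup{Re}\,R\geq\alpha\sum_ju_j^2|q_j|^2-C,\qquad |R|\leq\alpha\sum_ju_j^2|q_j|^2+C.$$
The real part of $\Theta$ differs from the unshifted $\Theta$ by a term independent of $\mathbf q$.

\medskip
\noindent(ii). \emph{Integration over $\tau$.} The shift does not depend on $\tau$. Two integrations by parts show that
$$\Big|\int_1^2d\tau\,\vartheta'(\tau)\tau^{2n-1}e^{-\tau^2R-\ii\tau\Theta}\Big|\leq C^n\frac{(1+|R|)^2}{1+|\Theta|^2}\sup_{1\leq\tau\leq2}e^{-\tau^2\textup{Re}R+\tau\textup{Im}\Theta}.$$
The factors $(1+|R|)^2$ and $e^{bu_j|q_j|/4}$ are absorbed by the Gaussian at a cost $C^n$. I also have $|\kappa(q_j+\ii y_je)|\leq Ce^{-2b|q_j|}$, $|\chi|\leq w(p)e^{b\sum|q_j|/4}$, and $|d_j|\geq|u_j-\epsilon_ju_{j_0}|$. Therefore
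\begin{equation}\label{AfterTau}
|\widetilde{\mathcal I}(\mathbf t)|\leq C^nw(p)\prod_{j\neq j_0}e^{-\Lambda|u_j-\epsilon_ju_{j_0}|/\br{u_j}}\int d\mathbf q\,\br{\textup{Re}\,\Theta}^{-2}\prod_je^{-b|q_j|-\frac\alpha4u_j^2|q_j|^2}.
\end{equation}

\medskip
\noindent(iii). \emph{Integration over the momenta.} Let $j_1$ be the index of a longest line. Then
$$\big|e\cdot\nabla_{q_{j_1}}\textup{Re}\,\Theta-\sigma_{j_1}u_{j_1}|v|\big|\leq\frac{2u_{j_1}}{m_*}\sum_j|q_j|.$$
On the convex set $\sum|q_j|\leq m_*|v|/4$, this derivative has a constant sign and modulus at least $u_{j_1}|v|/2$. On that set, the integral of $\br{\textup{Re}\,\Theta}^{-2}$ over $e\cdot q_{j_1}$ is at most $2\pi/(u_{j_1}|v|)$. The two transverse components of $q_{j_1}$ contribute $C\br{u_{j_1}}^{-2}$, and each other $q_j$ contributes $C\br{u_j}^{-3}$. The complement of the set contributes at most $C^ne^{-c|v|}\prod_j\br{u_j}^{-3}$. For $|p|\leq1$, I simply drop the factor $\br{\textup{Re}\,\Theta}^{-2}$. In all cases, the integral in~(\ref{AfterTau}) is at most
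\begin{equation}\label{AfterQ}
C^n\frac{\br{u_{j_1}}}{u_{j_1}\br{p}}\prod_j\br{u_j}^{-3}\leq\frac{C^n}{u_{j_1}\br{p}}\prod_j\br{u_j}^{-2}.
\end{equation}

\medskip
\noindent(iv). \emph{Integration over the times.} For fixed lengths, use the differences $s_j-s_{j_1}$ as the remaining coordinates. By connectedness, some other line overlaps the longest one, and for that line $|s_j-s_{j_1}|\leq u_{j_1}$. The other differences are at most $S$ in modulus. These coordinates therefore range over a volume of at most $2nu_{j_1}(2S)^{n-2}$, which cancels the factor $u_{j_1}^{-1}$ in~(\ref{AfterQ}).

For the lengths I use that, uniformly in $u'\geq0$,
$$\int_0^\infty du\,\br{u}^{-2}e^{-\Lambda|u-u'|/\br{u}}\leq\frac C{1+\Lambda}\leq\frac{Cn}{\br{p}}.$$
Indeed, $\br{u}$ is comparable to $\br{u'}$ where $|u-u'|\leq\br{u}/2$, and the exponential is at most $e^{-\Lambda/2}$ elsewhere. For each possible value of $j_0$, I apply this to the lengths $u_j$ with $j\neq j_0$ and then integrate over $u_{j_0}$. This bounds~(\ref{Dilate}) by $C^nw(p)S^{n-2}n^{n-1}\br{p}^{-n}$. After multiplying by $g^n/n!$ and summing over the $4^n$ labels, the $n$th term of the lemma is at most
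$$C^ng^2\br{p}^{-2}\big(gS/\br{p}\big)^{n-2}w(p).$$
These terms are summable if $c_0$ is small.
\end{proof}

Beyond the mean free time I can use Prop.~\ref{Kernel}, because the tail of $\br{u}^{-3}$ beyond $u=\br{p}/g$ is again of order $\br{p}^{-2}$. This requires stable weights, which the next proposition provides.

\begin{proposition}\label{Moment}
There is a constant $A>0$, independent of $g$, such that the following statements hold with $W_t=W+Agt$.
\begin{enumerate}
\item For every density matrix $\rho$ and all $t\geq0$,
\begin{equation}\label{ExpMom}
\Tr[W(P)\rho_t]\leq2\Tr[W(P)\rho]+Agt.
\end{equation}
The weights $W_t^\gamma$, $0\leq\gamma\leq1$, are $t$-stable.
\item If $0<\gamma\leq1$ and $|\chi|\leq W^\gamma$, then $|(\mcm_0(\infty)^*-g\mcl^*)\chi|\leq Cg^2\br{p}^{-2}W^\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $0<t\leq\infty$, let $S=\min\{t/2,\,c_0\br{p}/g\}$, so that $\br{S}^{-2}\leq C(\br{t}^{-2}+g^2\br{p}^{-2})$. Split $\mcm_0(t)$ using $\vartheta(u/S)$. Equations~(\ref{Defh}) and~(\ref{OneLine}), together with Lem.~\ref{Fast}, give for $|\chi|\leq w$
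\begin{equation}\label{Split}
\big|(\mcm_0(t)^*-g\mcl^*)\chi(p)\big|\leq Cg\big(g\br{p}^{-2}+\br{S}^{-2}\big)w(p)+\int_S^tdu\,|K_0(u)^*\chi(p)|.
\end{equation}
I also note that, since $\Phi_s$ is a positive map,
\begin{equation}\label{PosNorm}
\|\Phi_s\|_w=\big\|w^{-1}(\Phi_s)_0^*w\big\|_\infty.
\end{equation}

Part (1): Until $A$ is chosen, the constants will not depend on it. Suppose that~(\ref{ExpMom}) holds for all $\rho$ and all $t\leq T$. This is true for $T=0$. Then $(\Phi_s)_0^*W_t\leq2W_t$ for $s\leq\min\{t,T\}$. By~(\ref{PosNorm}) and the second bound in~(\ref{Crude}), $W_t$ is $t$-stable for every $t\leq T+\delta$, where $\delta>0$ is bounded below for $T$ in a bounded set. For these $t$, Prop.~\ref{Kernel} and Lem.~\ref{Fiber} yield
$$|K_0(t)^*W|\leq Cg\br{t}^{-3}(W+Agt).$$
Insert this in~(\ref{Split}) and use Part (1) of Lem.~\ref{Boltz}. For some $C_1>0$ and all $t\leq T+\delta$,
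$$\mcm_0(t)^*W\leq C_1g-(cg-Cg^2)\br{p}^{-2}W+Cg\br{t}^{-2}W+CAg^2.$$
The second term can be dropped for small $g$.

If $\Tr[W(P)\rho]<\infty$, then $y(t)=\Tr[W(P)\rho_t]$ is locally bounded by~(\ref{Crude}). The functions $[\rho_s]_0$ are probability densities, so~(\ref{Master}) implies
$$y(t)\leq y(0)+(C_1+CAg)gt+Cg\sup_{s\leq t}y(s),\qquad t\leq T+\delta.$$
Choose $A=4C_1$ and take $g$ so small that $Cg\leq\frac14$. Then~(\ref{ExpMom}) holds up to time $T+\delta$, and by iteration it holds for all times. Finally, $(\Phi_s)_0^*$ is a Markov operator. Jensen's inequality gives $(\Phi_s)_0^*W_t^\gamma\leq(2W_t)^\gamma$ for $s\leq t$, and stability follows from~(\ref{PosNorm}).

Part (2): By Part (1), Prop.~\ref{Kernel}, and Lem.~\ref{Fiber}, I have $|K_0(u)^*\chi|\leq Cg\br{u}^{-3}W_u^\gamma$ for all $u$. Take $t=\infty$ in~(\ref{Split}), so that $gS=c_0\br{p}$. The last term there is at most
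$$CgS^{-2}\big(W^\gamma+(gS)^\gamma\big)\leq Cg^3\br{p}^{-2}W^\gamma.\qedhere$$
\end{proof}

\section{Smoothness of the fiber kernels $K_k(t)$}\label{SecSmooth}

For $j=0,\dots,4$, define the norms $|\chi|_j=\|W^{-j/96}\chi\|_\infty$. Put $\mcm_k=\mcm_k(\infty)$ and
$$\mca_k=\ii k\cdot v+\mcm_k^*,\qquad \mcv=v-\ii\nabla_k\mcm_k^*\big|_{k=0}.$$
The vector of operators $\mcv$ is the velocity corrected by the displacement that occurs during collisions.

\begin{lemma}\label{Smooth}
Let $|k|\leq1$. The following bounds hold whenever the indices of the norms are at most $4$.
\begin{enumerate}
\item For $n=0,1,2$, $\ |\nabla_k^nK_k(t)^*\chi|_{j+n}\leq Cg\br{t}^{n-3+1/24}|\chi|_j$.
\item $|(\mcv-v)\chi|_{j+1}\leq Cg|\chi|_j$, $\ |(\mca_k-\mca_0)\chi|_{j+1}\leq C|k||\chi|_j$, and
$$|(\mca_k-\mca_0-\ii k\cdot\mcv)\chi|_{j+2}\leq Cg|k|^{7/4}|\chi|_j.$$
\end{enumerate}
The operators $\mca_0$ and $\mcv$ preserve real functions, and $\mca_k1=\ii k\cdot v$.
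\end{lemma}

\begin{proof}
By~(\ref{FiberDiagram}), each derivative in $k$ inserts a mark with the operator $\ii\mathsf v$, whose time is integrated over $[0,t]$. Since $|p|W_t^{-1/192}$ is bounded uniformly in $p$ and $t$, the components of $\mathsf v$ are uniformly bounded from the weight $W_t^{(i+1)/96}$ to the weight $W_t^{i/96}$. These weights are $t$-stable. Proposition~\ref{Kernel} and Lem.~\ref{Fiber} therefore give
$$|\nabla_k^nK_k(t)^*\chi|\leq Cg\,t^n\br{t}^{-3}W_t^{(j+n)/96}|\chi|_j.$$
Part (1) follows because $W_t\leq C\br{t}W$. The first two bounds of Part (2) follow by integrating the case $n=1$ over $t$. For the third, the first-order Taylor remainder of $K_k(t)^*\chi$ is bounded in the norm $|\cdot|_{j+2}$ by
$$Cg\br{t}^{-3+1/24}\min\{|k|\br{t},\,|k|^2\br{t}^2\}\,|\chi|_j\leq Cg|k|^{7/4}\br{t}^{-5/4+1/24}|\chi|_j,$$
which is integrable in $t$. The final assertions follow from~(\ref{Sym}).
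\end{proof}

\section{The diffusion constant}\label{SecConst}

The following proposition takes the place of the expansion of an isolated eigenvalue in~\cite{Clark}.

\begin{proposition}\label{Corrector}
There is a $D>0$ with $|gD-D_{\textup{kin}}|\leq Cg$ that has the following property. For every unit vector $e$ there are real functions $\chi_1,\chi_2$, with $|\chi_1|_1+|\chi_2|_3\leq C$, such that for $k=g\varepsilon e$ and $0\leq\varepsilon\leq1$,
$$\big|\mca_k(1+\ii\varepsilon\chi_1-\varepsilon^2\chi_2)+D|k|^2\big|_4\leq Cg\varepsilon^{11/4}.$$
\end{proposition}

\begin{proof}
Write $\mca_0=g(\mcl^*+\mathcal R)$, and let $\gamma$ be $\frac1{96}$ or $\frac3{96}$. By Part (2) of Lem.~\ref{Boltz} and Part (2) of Prop.~\ref{Moment}, the operator $\mathcal R\mcg$ has norm at most $Cg$ on the space with norm $\|\br{p}^2W^{-\gamma}\psi\|_\infty$. On this space I can define by Neumann series
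$$\mcg_g=\mcg(1-\mathcal R\mcg)^{-1},\qquad \nu_g(\psi)=\nu\big((1-\mathcal R\mcg)^{-1}\psi\big).$$
With $\tilde\psi=(1-\mathcal R\mcg)^{-1}\psi$, I have
\begin{equation}\label{Poisson}
\mca_0\mcg_g\psi=g\big(\nu(\tilde\psi)-\tilde\psi+\mathcal R\mcg\tilde\psi\big)=g\big(\nu_g(\psi)-\psi\big).
\end{equation}
The functional $\nu_g$ is invariant under orthogonal transformations, so $\nu_g(e\cdot v)=0$. Define
\begin{equation}\label{DefD}
\chi_1=\mcg_g(e\cdot v),\qquad \chi_2=\mcg_g(e\cdot\mcv\chi_1),\qquad D=g^{-1}\nu_g(e\cdot\mcv\chi_1).
\end{equation}
The case $\gamma=\frac1{96}$ gives $|\chi_1|_1\leq C$. Hence $|\mcv\chi_1|\leq CW^{2/96}\leq C\br{p}^{-2}W^{3/96}$, and the case $\gamma=\frac3{96}$ gives $|\chi_2|_3\leq C$. The number $D$ is real, and it is independent of $e$ by rotation covariance. Replacing $\mcg_g,\mcv,\nu_g$ by $\mcg,v,\nu$ changes $gD$ by $O(g)$. Part (3) of Lem.~\ref{Boltz} then gives $gD=D_{\textup{kin}}+O(g)>0$.

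By~(\ref{Poisson}), $\mca_0\chi_1=-g\,e\cdot v$ and $\mca_0\chi_2=g^2D-g\,e\cdot\mcv\chi_1$. Together with $\mca_k1=\ii g\varepsilon\,e\cdot v$, these identities yield
$$\mca_k(1+\ii\varepsilon\chi_1-\varepsilon^2\chi_2)+D|k|^2=\ii\varepsilon(\mca_k-\mca_0-\ii k\cdot\mcv)\chi_1-\varepsilon^2(\mca_k-\mca_0)\chi_2.$$
The claimed bound follows from Lem.~\ref{Smooth}.
\end{proof}

\section{Proof of the main theorem}\label{SecProof}

\begin{proof}[Proof of Thm.~\ref{MainThm}]
I first prove an estimate for any trace class operator $\rho$, not necessarily positive, with $\|\rho\|_{W^{1/24}}<\infty$. Let $k=g\varepsilon e$ as in Prop.~\ref{Corrector}, and put $f_s=[\Phi_s\rho]_k$ and $\varphi_s(k)=(1|f_s)=\Tr[e^{\ii k\cdot X}\Phi_s\rho]$. By stability and Lem.~\ref{Fiber},
$$\int W^{1/24}|f_s|\leq C\|\rho\|_{W_t^{1/24}},\qquad s\leq t.$$
For $|\chi|_3<\infty$, equation~(\ref{Master}) can be written as
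$$\int_0^tds\,(\mca_k\chi|f_s)=I_{k,t}(\chi),\qquad I_{k,t}(\chi):=(\chi|f_t-f_0)+\int_0^tds\int_{t-s}^\infty du\,(K_k(u)^*\chi|f_s).$$
Part (1) of Lem.~\ref{Smooth} gives $|I_{k,t}(\chi)|\leq C|\chi|_3\|\rho\|_{W_t^{1/24}}$, and~(\ref{Sym}) gives $I_{k,t}(1)=\varphi_t(k)-\varphi_0(k)$. With the test function of Prop.~\ref{Corrector}, I obtain
\begin{equation}\label{Heat}
\varphi_t(k)-\varphi_0(k)+D|k|^2\int_0^t\varphi_s(k)ds=-\ii\varepsilon I_{k,t}(\chi_1)+\varepsilon^2I_{k,t}(\chi_2)+O\big(gt\varepsilon^{11/4}\|\rho\|_{W_t^{1/24}}\big).
\end{equation}
If $\mathcal E(t)$ denotes the right side, then
$$\varphi_t(k)-e^{-D|k|^2t}\varphi_0(k)=\mathcal E(t)-D|k|^2\int_0^te^{-D|k|^2(t-s)}\mathcal E(s)ds,$$
whose modulus is at most $2\sup_{s\leq t}|\mathcal E(s)|$. Hence, for $\varepsilon=|k|/g\leq1$,
\begin{equation}\label{Key}
\big|\Tr[e^{\ii k\cdot X}\Phi_t\rho]-e^{-D|k|^2t}\Tr[e^{\ii k\cdot X}\rho]\big|\leq C\big(\varepsilon+gt\varepsilon^{11/4}\big)\|\rho\|_{W_t^{1/24}}.
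\end{equation}
For the rest of the proof, $\rho$ is a density matrix.

\medskip
\noindent Part (1): Here $\varepsilon=|\xi|(gt)^{-1/2}$ and $gt\geq1$. If $\varepsilon>1$, then~(\ref{Rate}) is trivial. Otherwise it follows from~(\ref{Key}), because
$$\varepsilon+gt\varepsilon^{11/4}\leq2\br{\xi}^3(gt)^{-3/8},\qquad \|\rho\|_{W_t^{1/24}}\leq C(gt)^{1/24}\Tr[W(P)\rho].$$
The characteristic function of $t^{-1/2}X$ therefore converges to the Gaussian one when $\Tr[W(P)\rho]<\infty$. Such states are dense in trace norm and $\Phi_t$ is a contraction, so the convergence holds for every density matrix.

\medskip
\noindent Part (2): In this part and the next, constants may depend on $g$ and $\rho$. By polarization, it is enough to treat $\Sigma_t^2=\Tr[(e\cdot X)^2\rho_t]$. I first check that it is locally bounded. Let $y(t)=1-\textup{Re}\,\varphi_t(k)$. By~(\ref{Master}),~(\ref{Sym}), and the Cauchy--Schwarz inequality,
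$$|y'(t)|=\frac1{2M}\big|\Tr[\{k\cdot P,\sin(k\cdot X)\}\rho_t]\big|\leq\frac{|k|}M\Tr[P^2\rho_t]^{1/2}\sqrt{2y(t)}.$$
By~(\ref{ExpMom}), $y(t)=O(|k|^2)$ locally uniformly in $t$. Fatou's lemma shows that $\Sigma_t$ is locally bounded, and then $y(t)/|k|^2\to\Sigma_t^2/2$ as $\varepsilon\to0$.

Next I compare $I_{k,t}(\chi_1)$ with the real number $I_{0,t}(\chi_1)$. Write
$$e^{\ii k\cdot X/2}\rho_se^{\ii k\cdot X/2}-\rho_s=(e^{\ii k\cdot X/2}-1)\rho_se^{\ii k\cdot X/2}+\rho_s(e^{\ii k\cdot X/2}-1).$$
The Cauchy--Schwarz inequality gives
$$\int W^{1/96}\big|[\rho_s]_k-[\rho_s]_0\big|\leq C|k|\Sigma_s\Tr[W(P)^{2/96}\rho_s]^{1/2}\leq C|k|\Sigma_s\br{s}^{1/96}.$$
By Lem.~\ref{Smooth}, $|(K_k(u)-K_0(u))^*\chi_1|_2\leq C|k|\br{u}^{-2+1/24}$. Inserting both bounds in the definition of $I_{k,t}$, I find
$$|\textup{Im}\,I_{k,t}(\chi_1)|\leq C|k|\br{t}^{1/12}\big(1+\sup_{s\leq t}\Sigma_s\big).$$
Now take the real part of~(\ref{Heat}), divide by $|k|^2$, and let $\varepsilon\to0$ with $t$ fixed. This gives
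$$|\Sigma_t^2-\Sigma_0^2-2Dt|\leq C\br{t}^{1/12}\big(1+\sup_{s\leq t}\Sigma_s\big).$$
It follows first that $\sup_{s\leq t}\Sigma_s=O(t^{1/2})$, and then that $\Sigma_t^2=2Dt+O(t^{7/12})$. This implies the claim.

\medskip
\noindent Part (3): By density, I may assume that $\Tr[W(P)\rho]<\infty$. Fix vectors $\xi_j,\xi_j'\in\R^3$. Put $\tau_j=Nt_j$ and
$$O_j=E^+_{\xi_j/\sqrt N}E^-_{\xi_j'/\sqrt N},\qquad k_j=N^{-1/2}\sum_{i\geq j}(\xi_i-\xi_i'),\qquad Z_j=\Tr\big[e^{\ii k_j\cdot X}\Phi_{\tau_j}[\bm_{j-1}]\rho\big],$$
where $\bm_j$ is the list of the marks $(\tau_i,O_i,1)$ with $i\leq j$. In each diagram, either no line crosses $\tau_j$, or $\tau_j$ lies inside a connected component $[s,s']$. Hence
$$\Phi_{\tau_{j+1}}[\bm_j]=\Phi_{\tau_{j+1}-\tau_j}O_j\Phi_{\tau_j}[\bm_{j-1}]+\int_{0<s<\tau_j<s'<\tau_{j+1}}ds\,ds'\,\Phi_{\tau_{j+1}-s'}K(s'-s)[\bm'']\Phi_s[\bm'],$$
where $\bm'$ and $\bm''$ are the marks of $\bm_j$ before and after $s$.

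The weight $w=W_{\tau_n}^{1/24}$ is $\tau_n$-stable, and $\|\rho\|_w=O(N^{1/24})$. By Lem.~\ref{Decouple} and Prop.~\ref{Kernel}, the operators on which the leftmost factors $\Phi$ act have $w$-norms $O(N^{1/24})$ and $O(N^{1/24}\br{s'-s}^{-3})$, respectively. Apply~(\ref{Key}) to these factors with $k=k_{j+1}$, so that $\varepsilon+gt\varepsilon^{11/4}=O(N^{-3/8})$. In the integral, the main term vanishes by~(\ref{Ward}), and $\br{s'-s}^{-3}$ is integrable over $s<\tau_j<s'$. Therefore
$$Z_{j+1}=e^{-D|k_{j+1}|^2(\tau_{j+1}-\tau_j)}Z_j+O(N^{-1/3}).$$
Using~(\ref{Key}) for $Z_1$ as well, I conclude that
\begin{equation}\label{MultiChar}
Z_n\longrightarrow\mathbb E\Big[\exp\Big(\ii\sum_j(\xi_j-\xi_j')\cdot\mathbf B_{t_j}\Big)\Big].
\end{equation}
By the interpretation of $\Phi_t[\bm]$ following~(\ref{Dyson}), Fourier inversion and dominated convergence prove the statement for Schwartz functions $F_j$. Taking $\xi_n'=0$ in~(\ref{MultiChar}) and using L\'evy's continuity theorem extends it to the case in which $F_1,\dots,F_{n-1}$ are Schwartz functions and $F_n$ is bounded and continuous almost everywhere.

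In the general case, choose Schwartz functions $\tilde F_j$ with $\sup|\tilde F_j|\leq\sup|F_j|$ and $\mathbb E[|F_j-\tilde F_j|^2(\mathbf B_{t_j})]\leq\delta^2$. With the arguments suppressed,
$$Y_N-\tilde Y_N=\sum_jF_n\cdots F_{j+1}(F_j-\tilde F_j)\tilde F_{j-1}\cdots\tilde F_1.$$
By the case just proved, the Hilbert--Schmidt norm of $(Y_N-\tilde Y_N)(\rho^{1/2}\otimes|\Omega\rangle\langle\Omega|)$ has limit superior $O(\delta)$ as $N\to\infty$. Letting $\delta\to0$ completes the proof.
\end{proof}

\appendix

\section{From the gas to its fluctuation field}

\begin{proof}[Proof of Thm.~\ref{GasThm}]
Expand $\Phi_t^{\eta,L}$ in its Dyson series and write $V(X-x_j)=(2\pi)^{-3}\int\widehat V(q)e^{\ii q\cdot(X-x_j)}dq$. Group the vertices that involve the same gas particle into a \emph{cluster}. A cluster of size $n$ consists of times $s_1<\dots<s_n$, sides $\sigma_i=\pm$, and momenta $q_i$. It acts on the test particle by multiplication by $e^{\ii q_i\cdot X}$ on the side $\sigma_i$ at time $s_i$.

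The expectation over the gas particle is that of a product of Weyl operators in a Gaussian state. The factorial moments of a Poisson variable are the powers of its mean. Hence $\Phi_t^{\eta,L}$ has the form~(\ref{Dyson}), with clusters in place of lines and with $g\,d\mu$ replaced by
\begin{equation}\label{Cluster}
\eta(2\pi)^{3/2}L^3e^{-\frac{L^2}2|\sum q_i|^2}\,e^{-\alpha|\sum s_iq_i|^2}\,e^{\ii\Psi}\prod_{i=1}^n\frac{-\ii\sigma_i\lambda\widehat V(q_i)}{(2\pi)^3\sqrt\eta}\,ds_i\,dq_i.
\end{equation}
The real phase $\Psi$ comes from the Weyl relations. It is quadratic in the $q_i$ and independent of $L$.

In each cluster, use $L\sum q_i$ as a variable in place of $q_1$, and bound $\widehat V(q_1)$ by its supremum. This gives an integrable majorant that does not depend on $L$ and has total mass at most $\eta(C\lambda\eta^{-1/2}t)^n/n!$. The insertions are strongly continuous in the $q_i$. By dominated convergence the strong limit $\Phi_t^\eta$ exists, and it is obtained by replacing $(2\pi)^{3/2}L^3e^{-L^2|\sum q_i|^2/2}$ in~(\ref{Cluster}) by $(2\pi)^3\delta(\sum q_i)$.

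In the limit, the clusters of size one have $q_1=0$ and cancel between the two sides. The clusters of size two are exactly the lines, with the measure $g\,d\mu$. For $n\geq3$, eliminating $q_1$ gives $\sum s_iq_i=\sum_{i\geq2}(s_i-s_1)q_i$. The integral over $q_n$ is then at most $C\br{s_n-s_1}^{-3}$, uniformly in the other momenta. The total variation of the clusters with $n\geq3$ is therefore at most
$$\delta=\sum_{n\geq3}\eta\Big(\frac{C\lambda}{\sqrt\eta}\Big)^nt\int_0^t\frac{u^{n-2}}{(n-2)!}\br{u}^{-3}du\leq C\frac{\lambda^3t}{\sqrt\eta}\,e^{C\lambda t/\sqrt\eta},$$
where I used $u^{n-2}\leq u\,t^{n-3}$.

Now hold the clusters with $n\geq3$ fixed and sum over the lines. This gives a map $\Phi_t[\bm]$ whose marks have $\theta=1$ and are multiplications by unitary operators. It is a contraction on $\mathcal B_1(L^2(\R^3))$, because the coupled evolution is unitary. Hence $\|\Phi_t^\eta-\Phi_t\|\leq e^\delta-1$, which proves the stated bound. The Gaussian limit follows from this bound,~(\ref{Rate}), the fact that $\lambda^2D$ is bounded away from zero, and the density argument used for Part (1) of Thm.~\ref{MainThm}.
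\end{proof}

\begin{thebibliography}{99}

\bibitem{BDH} A. Black, R. Drogin, F. Hern\'andez: \emph{Self-consistent equations and quantum diffusion for the Anderson model}, preprint (2025).

\bibitem{BLB} T. Bodineau, P. Le Bris: \emph{Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas}, arXiv:2602.16440.

\bibitem{Brydges} D. C. Brydges: \emph{A short course on cluster expansions}, in Critical Phenomena, Random Systems, Gauge Theories (Les Houches 1984), North-Holland (1986).

\bibitem{BS} D. C. Brydges, T. Spencer: \emph{Self-avoiding walk in 5 or more dimensions}, Commun. Math. Phys. \textbf{97} (1985).

\bibitem{Clark} J. T. Clark: \emph{Diffusive limit for a quantum linear Boltzmann dynamics}, arXiv:1011.2439.

\bibitem{DF} W. De Roeck, J. Fr\"ohlich: \emph{Diffusion of a massive quantum particle coupled to a quasi-free thermal medium}, Commun. Math. Phys. \textbf{303} (2011).

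\bibitem{DFP} W. De Roeck, J. Fr\"ohlich, A. Pizzo: \emph{Quantum Brownian motion in a simple model system}, Commun. Math. Phys. \textbf{293} (2010).

\bibitem{DKpolymer} W. De Roeck, A. Kupiainen: \emph{`Return to equilibrium' for weakly coupled quantum systems: a simple polymer expansion}, Commun. Math. Phys. \textbf{305} (2011).

\bibitem{DK} W. De Roeck, A. Kupiainen: \emph{Diffusion for a quantum particle coupled to phonons in $d\geq3$}, Commun. Math. Phys. \textbf{323} (2013).

\bibitem{Diosi} L. Di\'osi: \emph{Quantum master equation of a particle in a gas environment}, Europhys. Lett. \textbf{30} (1995).

\bibitem{Erdos} L. Erd\H{o}s: \emph{Linear Boltzmann equation as the long time dynamics of an electron weakly coupled to a phonon field}, J. Stat. Phys. \textbf{107} (2002).

\bibitem{ESY} L. Erd\H{o}s, M. Salmhofer, H.-T. Yau: \emph{Quantum diffusion of the random Schr\"odinger evolution in the scaling limit}, Acta Math. \textbf{200} (2008).

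\bibitem{GM} P. W. Glynn, S. P. Meyn: \emph{A Liapounov bound for solutions of the Poisson equation}, Ann. Probab. \textbf{24} (1996), 916--931.

\bibitem{Hornberger} K. Hornberger: \emph{Master equation for a quantum particle in a gas}, Phys. Rev. Lett. \textbf{97} (2006), 060601.

\bibitem{LP} J. Lampart, P. Pickl: \emph{Dynamics of a tracer particle interacting with excitations of a Bose--Einstein condensate}, arXiv:2011.14428.

\bibitem{MT} S. P. Meyn, R. L. Tweedie: \emph{Markov Chains and Stochastic Stability}, 2nd ed., Cambridge University Press (2009).

\bibitem{PSV} G. C. Papanicolaou, D. Stroock, S. R. S. Varadhan: \emph{Martingale approach to some limit theorems}, in Papers from the Duke Turbulence Conference, Duke University (1977).

\bibitem{Ruelle} D. Ruelle: \emph{Statistical Mechanics: Rigorous Results}, Benjamin (1969).

\bibitem{Vacchini} B. Vacchini: \emph{Completely positive quantum dissipation}, Phys. Rev. Lett. \textbf{84} (2000), 1374.

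\bibitem{VaccHorn} B. Vacchini, K. Hornberger: \emph{Quantum linear Boltzmann equation}, Phys. Rep. \textbf{478} (2009), 71--120.

\end{thebibliography}

\end{document}
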